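\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry}

\theoremstyle{plain}
\newtheorem{fthm}{Theorem}[section]
\newtheorem{flemma}{Lemma}[section]
\newtheorem{fprop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{fdefi}{Definition}[section]
\newtheorem{fexmp}{Example}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\arccot}{arccot}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hb}{\overline{\mathbb{H}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\bs}{\mathbf{s}}

\begin{document}

\title{On the Large Volume Limits of General Inverse $\sigma_k$ Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

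\begin{abstract}
We prove that the solvability of a general inverse $\sigma_k$ equation is equivalent to the existence of a family of Bridgeland stability conditions. Let $M$ be a smooth complex projective variety, $H=[\omega]$ an ample class, $\alpha$ a rational divisor class, and $g$ a function in the Laguerre--P\'olya class. The central charges $-\int_M e^{-ik\alpha}g(-ikH)\ch(\cdot)\td(M)$ define a large volume limit of stability conditions if and only if the equation $(e^{\chi}\wedge g(\omega))^{(n,n)}=c_*\omega^n/n!$ has an admissible solution $\chi\in\alpha$ for some $c_*>0$. This covers the Monge--Amp\`ere equation, the twisted J-equation, and the twisted supercritical deformed Hermitian--Yang--Mills equation in every dimension. As an application, we obtain a tensor product theorem, which is a counterpart of level set convexity for arbitrary objects of the derived category.
\end{abstract}
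\maketitle

\section{Introduction}

Let $M$ be a smooth complex projective variety of dimension $n\geq1$, let $\omega$ be a K\"ahler form representing an ample class $H$, and let $\alpha\in N^1(M)_{\mathbb Q}$. A real power series $g(y)=\sum g_jy^j$ with $g_0=1$ and a constant $c_*$ determine the equation
\begin{align}\label{eq:pde}
\bigl(e^{\chi}\wedge g(\omega)\bigr)^{(n,n)}=c_*\,\omega^n/n!
\end{align}
for a closed real $(1,1)$-form $\chi\in\alpha$. In terms of the eigenvalues $\lambda$ of $\omega^{-1}\chi$, it is the general inverse $\sigma_k$ equation
\begin{align*}
f(\lambda)\coloneqq\lambda_1\cdots\lambda_n-\sum_{k=0}^{n-1}c_k\sigma_k(\lambda)=c_*,\qquad c_k=-(n-k)!\,g_{n-k}.
\end{align*}
The choice $g=1$ gives the complex Monge--Amp\`ere equation \cite{Yau}. The choices $g=1-by$ and $g=\sin(\vartheta-y)/\sin\vartheta$ with $\vartheta\in(0,\pi)$ give the J-equation and the supercritical deformed Hermitian--Yang--Mills (dHYM) equation when $c_*=0$, and their twisted versions \cite{Chen} when $c_*>0$.

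Lin \cite{Lin1} showed that $\{f>0\}$ has a component $\Gamma^n_f$ inside a translate of the positive orthant exactly when the diagonal restriction $r_f(x)=g(d/dx)x^n$ is right-Noetherian. In the strict case he proved that $\partial\Gamma^n_f$ is convex, and in \cite{Lin2} he solved the equation in the presence of a $C$-subsolution. Criteria of Nakai--Moishezon type were obtained by Chen \cite{Chen}, Song \cite{Song}, Datar--Pingali \cite{DP}, and Chu--Lee--Takahashi \cite{CLT}. For right-Noetherian polynomials they are due to Chen--Nie--Xu \cite{CNX} and Fu--Li--Zhang--Zhang \cite{FLZZ}; see also Fang--Ma \cite{FM}.

These criteria compare the equation with the subvarieties of $M$. Mirror symmetry suggests that the equation should be compared with Bridgeland stability conditions \cite{Bri} on the derived category $\Db(M)$; see Collins--Yau \cite{CY}. On surfaces, the dHYM equation has been related to the stability of line bundles by Collins--Shi \cite{CS}, Fan \cite{Fan}, M\"akel\"a \cite{Mak}, and others. In higher dimensions, Bayer \cite{Bay} introduced polynomial stability conditions, in which the volume is a formal parameter, and Dervan--McCarthy--Sektnan \cite{DMS} attached differential equations to them. That actual stability conditions exist on every projective manifold is a recent theorem of Li \cite{Li1}, developed further in \cite{LLL,CF,Cheng}. To leading order, their central charges are $-\int e^{-B-i\omega}\ch$, which is the case $g=1$.

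In this work we prove that the equation decides whether the stability conditions attached to $g$ exist. We begin with the definitions.

\begin{fdefi}[Laguerre--P\'olya class]
We write $g\in\mathcal{LP}$ if $g$ is a locally uniform limit of polynomials $\prod_j(1-b_jy)$ with $b_j\in\R$.
\end{fdefi}

The three examples above belong to $\mathcal{LP}$. For $g\in\mathcal{LP}$, the polynomial $r_f$ is real rooted by the Hermite--Poulain theorem, so $\Gamma^n_f$ exists \cite[Proposition 2.2, Theorem 2.3]{Lin1}.

\begin{fdefi}[Threshold]
For a subvariety $V\subseteq M$, put $w_V(t)\coloneqq\int_Ve^{\alpha+tH}g(H)$. Let $\tau_g(\alpha)$ be the infimum of all $\tau$ such that $w_V(t)\geq0$ for every $V$ and every $t\geq\tau$.
\end{fdefi}

Let $N\subseteq N^1(M)_\R$ be the span of $\alpha$ and $H$. For $G\in\Db(M)$ we use the Hilbert polynomial and its rescaled norms
\begin{align*}
P_x(G)\coloneqq\int_Me^x\ch(G)\td(M),\qquad \|G\|_{x,a}^2\coloneqq\sum_{\nu}a^{2|\nu|}\,|\partial^\nu P_x(G)|^2,
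\end{align*}
where $x\in N$, $a>0$, and $\nu$ runs over multi-indices in a fixed basis of $N$. All stability conditions below have the support property with respect to the lattice $\Lambda$ of these polynomials. Li's construction provides stability conditions $\sigma_{x,a}$ with central charge $-P_{x-iaH}$ for large $a$; see Proposition~\ref{P:Li}.

\begin{fdefi}[Large volume limit]\label{D:lvl}
The pair $(g,\alpha)$ \emph{defines a large volume limit} if there is a constant $C$ and, for every real $k\geq C$, a continuous path of stability conditions $\sigma^g_{k,t}$, $t\in[0,\infty)$, such that:
\begin{enumerate}
\item[(i)] the central charge is $Z_{k,t}(G)=-\int_Me^{-ik(\alpha+tH)}g(-ikH)\ch(G)\td(M)$;
\item[(ii)] every semistable object satisfies $\|G\|_{0,k(1+t)}\leq C|Z_{k,t}(G)|$;
\item[(iii)] for $t\geq C$, $\sigma^g_{k,t}$ is a small deformation of $\sigma_{0,kt}$.
\end{enumerate}
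\end{fdefi}

Condition (ii) is the support property in a form invariant under scaling. Condition (iii) says that the path continues Li's family, and it makes the path unique. Our main result is the following.

\begin{fthm}[Solvability and existence of stability conditions]\label{T:main}
For $g\in\mathcal{LP}$, the following are equivalent.
\begin{enumerate}
\item For some $c_*>0$, equation \eqref{eq:pde} has a smooth solution $\chi\in\alpha$ with eigenvalues in $\Gamma^n_f$.
\item $\tau_g(\alpha)<0$.
\item The pair $(g,\alpha)$ defines a large volume limit.
\end{enumerate}
When these hold, all skyscraper sheaves are $\sigma^g_{k,t}$-stable of phase $1$ for large $k$.
\end{fthm}

The equivalence of (1) and (2) comes from \cite{CNX,FLZZ}. The new statement is that they are equivalent to (3). For $g=1$ it says that the large volume limit exists exactly over the ample cone, and for general $g$ the ample cone is replaced by the region where the equation is solvable. When $\alpha$ is proportional to $H$, the central charges belong to the family proposed by Li in \cite{Li2}. We do not treat series outside $\mathcal{LP}$, so some right-Noetherian polynomials are not covered.

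\begin{fexmp}
Let $n=3$, $g=1-by$ with $b>0$, and $v=\ch(G)\td(M)$. Then
\begin{align*}
Z_{k,0}=-v_3+ik(\alpha-bH)v_2+\tfrac{k^2}{2}(\alpha^2-2b\alpha H)v_1-\tfrac{ik^3}{6}(\alpha^3-3b\alpha^2H)v_0.
\end{align*}
These central charges define a large volume limit if and only if $\alpha$ contains a K\"ahler form with $\chi^3=3b\chi^2\wedge\omega+c_*\omega^3$ for some $c_*>0$.
\end{fexmp}

The proof also gives new information on Li's stability conditions themselves. Let $\phi^-_a(G)$ be the smallest phase of $G$ with respect to $\sigma_{0,a}$.

\begin{fthm}[Tensor product theorem]\label{T:tensor}
Let $\vartheta\in(0,\pi)$, and let $L$ be a line bundle such that $\alpha=c_1(L)$ contains a form with $\sum_j\arccot\lambda_j<\vartheta$ everywhere. There is $a_1$ such that, for all $a\geq a_1$, all integers $k\geq1$, and all $G\in\Db(M)$,
\begin{align}\label{eq:tensor}
\phi^-_a(G)>1-\vartheta/\pi\quad\Longrightarrow\quad\phi^-_{a+k}(G\otimes L^k)>1-\vartheta/\pi.
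\end{align}
Conversely, if a line bundle $L$ satisfies \eqref{eq:tensor} for all such $a,k,G$, then $\tau_g(c_1(L))\leq0$ for $g=\sin(\vartheta-y)/\sin\vartheta$.
\end{fthm}

If $G$ is formally replaced by a form $\beta$, then \eqref{eq:tensor} says that $(\beta+k\chi)/(a+k)$ lies in $\Gamma^n_f$ whenever $\beta/a$ and $\chi$ do. This is the convexity proved by Yuan \cite{Yuan} and generalized in \cite{Lin1}.

Our method is modelled on G\aa rding's proof that hyperbolicity cones are convex \cite{Gar}. We replace $k$ by a variable in the upper half-plane, whose real axis carries the $t$-structures of Li's real reduction \cite{Li2}. The absence of zeros of a polynomial is replaced by the existence of stability conditions on this half-plane. A maximum principle that survives wall-crossing reduces existence to an estimate at infinity. We prove that estimate by induction on the dimension of supports, in the manner of the Nakai--Moishezon theorem.

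The paper is organized as follows. Section~\ref{sec:2} develops the maximum principle, recalls Li's stability conditions, and constructs the real families. Section~\ref{sec:3} proves the a priori estimate and Theorem~\ref{T:main}. Section~\ref{sec:4} contains the applications, including Theorem~\ref{T:tensor}.

\section{Preliminaries}\label{sec:2}

\subsection{Maximum Principles for Stability Conditions}
From now on we replace Bridgeland's central charge $Z$ and phase $\phi$ by $-\overline Z$ and $\theta=\pi(1-\phi)$. Thus $\theta(G[1])=\theta(G)-\pi$, and $\Hom(G,G')=0$ whenever $\theta^+(G)<\theta^-(G')$. Here $\theta^+$ and $\theta^-$ are the largest and smallest phases of the Harder--Narasimhan factors. The \emph{stable factors} of an object are obtained by refining its Harder--Narasimhan filtration by Jordan--H\"older filtrations. We write $m_\sigma$ for the mass and $\Hb$ for the closed upper half-plane. For a linear functional $U$ on $\Lambda$, put
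\begin{align*}
\|U\|_\sigma\coloneqq\sup_{G\text{ stable}}\frac{|U(G)|}{|Z(G)|}=\sup_{G\neq0}\frac{|U(G)|}{m_\sigma(G)}.
\end{align*}
We use three standard consequences of Bridgeland's deformation theorem \cite[Sections 6--8]{Bri}.

\begin{enumerate}
\item[(D1)] If $\|Z'-Z\|_\sigma$ is less than a small absolute constant, then $Z'$ lifts to a stability condition whose phases differ from those of $\sigma$ by $O(\|Z'-Z\|_\sigma)$ and whose masses differ by a factor at most $2$. We call it a \emph{small deformation} of $\sigma$; it depends continuously on $(\sigma,Z')$. Two stability conditions with the same central charge, whose phases differ by a constant less than $\pi$ at most, are equal. Two continuous lifts of a connected family of central charges agree if they agree at one point.
\item[(D2)] Along a $C^1$ path, the functions $\theta^\pm(G)$ and $\log m_\sigma(G)$ change at rate at most $\|\dot Z\|_\sigma$. A path of central charges lifts as long as the support constant stays bounded.
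\item[(D3)] Stable objects remain stable under a sufficiently small change of $\sigma$. Near $\sigma$, the function $\theta^+(G)$ is at most the largest phase of the $\sigma$-stable factors of $G$, and at least the phase of the last factor. The symmetric statement holds for $\theta^-$.
\end{enumerate}
By (D3), $\theta^+(G)$ is subharmonic and $\theta^-(G)$ is superharmonic in a holomorphic family. Also by (D3), the condition $\theta^+(G)<\pi/2$ is preserved along a path if $\Re Z$ is constant, or if all stable factors of $G$ of phase $\pi/2$ have $\Re\dot Z>0$.

A class $\cC$ of objects, invariant under shifts, is \emph{closed} for a family of stability conditions if it contains the stable factors of its objects for every member of the family.

\begin{flemma}\label{L:select}
Let $\sigma_z$ be a continuous family over a compact metric space and let $\cC$ be closed. Let $F_0(z,v)\in[-\infty,\infty)$ be continuous and bounded above on the stable classes. Suppose that $F_0(z,\sum v_j)\leq\max F_0(z,v_j)$ whenever the $v_j$ are classes of $\sigma_z$-stable objects of $\cC$ with the same phase. Then, for $\epsilon>0$, the function $F=F_0-\epsilon\log|Z_z|$ attains its supremum over the pairs $(z,G)$ with $G\in\cC$ stable for $\sigma_z$.
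\end{flemma}

\begin{proof}
We may assume that the supremum is finite. By the support property, a maximizing sequence $(z_j,G_j)$ has bounded classes. Pass to a subsequence with constant class $v$ and $z_j\to z$. The $\sigma_z$-stable factors of $G_j$ have bounded total mass, so only finitely many classes occur. Their phases differ from the phase of $G_j$ by $o(1)$, hence they all have the same phase for large $j$. One of these factors $G$ has $F_0(z,G)\geq F_0(z,v)$, and $|Z_z(G)|\leq|Z_z(v)|$.
\end{proof}

\begin{flemma}[Maximum principle]\label{L:max}
Let $\sigma_z$ be a continuous family over the closure of a bounded domain $\Omega\subset\mathbb C$, let $Z_z$ and $U_z$ be polynomial in $z$, and let $\cC$ be closed. Suppose that $T=U_z(G)/Z_z(G)$ lies in a closed convex set $\Delta$ for all stable $G\in\cC$. Let $\Phi$ be continuous and subharmonic near $\Delta$, with convex sublevel sets in $\Delta$, and let $h\in C(\overline\Omega)$ be harmonic. If $\Phi(T)\leq h(z)$ for all stable $G\in\cC$ when $z\in\partial\Omega$, then the same holds when $z\in\Omega$.
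\end{flemma}

\begin{proof}
The value of $T$ on a sum of classes with the same phase is a convex combination of its values on the summands. So Lemma~\ref{L:select} applies to $F_0=\Phi(T)-h+\epsilon|z|^2$. The maximum cannot occur at an interior point, since there the maximizing object stays stable nearby and $F$ is strictly subharmonic. As $|Z_z|$ is bounded below on stable objects, we may let $\epsilon\to0$.
\end{proof}

The next lemma adapts \cite[Proposition A.5]{BMS} to a closed class; compare \cite[Proposition 2.16]{Li2}.

\begin{flemma}\label{L:quad}
Let $\|\cdot\|$ be a Euclidean norm on $\Lambda_\R$, let $W,U_0,U_1$ be real functionals bounded by $C\|\cdot\|$, and put $U_r=(1-r)U_0+rU_1$. Let $\sigma_b$, $b\geq0$, be a $C^1$ path and let $\cC$ be closed. Suppose that every $\sigma_0$-stable $G\in\cC$ satisfies
\begin{align*}
|W(G)|\geq\delta\|G\|\quad\text{or}\quad U_0(G)U_1(G)\geq\delta\|G\|^2.
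\end{align*}
There are $\epsilon,C'>0$, depending only on $C$ and $\delta$, with the following property. If for every $b$ there are $r\in[0,1]$ and $\kappa_b$ with $|W|+|U_r|\leq\kappa_b|Z_b|+\epsilon\|\cdot\|$ on $\Lambda_\R$, then every $\sigma_b$-stable $G\in\cC$ satisfies $\|G\|\leq C'\kappa_b|Z_b(G)|$.
\end{flemma}

\begin{proof}
Put $Q=\delta^{-2}(1+C^2/\delta)W^2+\delta^{-1}U_0U_1-\|\cdot\|^2$. Then $Q\geq0$ on the $\sigma_0$-stable objects of $\cC$. Since $U_0U_1\leq U_r(U_0+U_1)$, the inequality $Q(v)\geq0$ implies $\|v\|\leq C''(|W(v)|+|U_r(v)|)$. For small $\epsilon$ it therefore implies $\|v\|\leq C'\kappa_b|Z_b(v)|$. In particular $-Q$ is positive definite on $\ker Z_b$, and so it is convex on each fibre of $Z_b$.

On a compact interval $[0,b_1]$, apply Lemma~\ref{L:select} to $F=\log\max(-Q,0)-3\log|Z_b|-Kb$, where $K>3\sup\|\dot Z_b\|$. A finite maximum cannot occur at $b>0$, since decreasing $b$ slightly would increase $F$. At $b=0$ we have $F=-\infty$. Hence $Q\geq0$ on all stable objects of $\cC$.
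\end{proof}

A \emph{disc} is a continuous family $\sigma_z$, $z\in\Hb$, whose central charge is polynomial in $z$. It is \emph{tempered} if its support constant, in a fixed norm, grows at most polynomially.

\begin{flemma}\label{L:disc}
Let $\sigma_z$ be a tempered disc and let $U_z$ be polynomial in $z$.
\begin{enumerate}
\item If $\|U_z\|_{\sigma_z}\leq K$ on $\R$, then the same holds on $\Hb$.
\item Suppose that $Z_z+rU_z$ lifts continuously over $(r,z)\in[0,1]\times\R$, starting from $\sigma_z$, with $\|U_z\|\leq K$. Then it lifts over $[0,1]\times\Hb$ to tempered discs, and phases and logarithms of masses change by at most $K$.
\item If $Z=W+iW'$ with $W,W'$ polynomial in $z$ and real for real $z$, then $\Im(W\overline{W'})\geq0$ on all stable objects.
\end{enumerate}
\end{flemma}

\begin{proof}
For (1), apply Lemma~\ref{L:max} on large half-discs with $\Phi=\log\max(|T|,K)$ and $h=\log K+\epsilon\Re\sqrt{1-iz}$, and let $\epsilon\to0$. For (2), part (1) and (D1) allow us to increase $r$ by a fixed amount at a time, and (D2) gives the bounds. For (3), apply (1) to $U=W-iW'$ with $K=1$.
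\end{proof}

The following is an analogue of Julia's lemma.

\begin{flemma}\label{L:julia}
Let $\sigma_z$ be a disc with $Z=W+iW'$, where $W,W'$ are polynomial in $z$. Let $\cC$ be closed, and assume $\Im(W\overline{W'})\geq0$ on its stable objects. Let $I$ be a compact segment in the open upper half-plane. Suppose that, for arbitrarily large $k$, the stable objects of $\cC$ over $kI$ satisfy $|W'|\leq(A/k)|Z|$. Then all stable objects of $\cC$ satisfy
\begin{align}\label{eq:julia}
\Im(W\overline{W'})\geq(c_I/A)\,\Im z\,|W'|^2,
\end{align}
where $c_I>0$ depends only on $I$. If $W,W'$ are real on $\R$, then for real $z$ they satisfy
\begin{align}\label{eq:hopf}
\dot WW'-W\dot W'\geq(c_I/A)\,W'^2,
\end{align}
where the dot denotes $d/dz$.
\end{flemma}

\begin{proof}
Put $T=W'/Z$ and $\epsilon=A/k$. The assumption means $|T+i/2|\leq1/2$. On this set, $\Psi(T)=\Im\bigl(1/(T-i\epsilon)\bigr)$ is harmonic, has convex superlevel sets, and is at least $1/(1+\epsilon)$. Over $kI$ we have $\Psi(T)\geq1/(4\epsilon)$.

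Let $h$ be the harmonic measure of $I$ in a fixed large half-disc slit along $I$. By Hopf's lemma, $h(z)\geq4c_I\Im z$ near $0$. Lemma~\ref{L:max} gives
\begin{align*}
\Psi(T)\geq\frac1{1+\epsilon}+\Bigl(\frac k{4A}-1\Bigr)h(z/k).
\end{align*}
Let $k\to\infty$ and use $1/T=W/W'+i$ to obtain \eqref{eq:julia}. An object stable at a real point is stable nearby, so we can differentiate \eqref{eq:julia} in $\Im z$. This gives \eqref{eq:hopf}.
\end{proof}

Without the bound over $kI$, the same differentiation gives $\dot WW'-W\dot W'\geq0$.

\subsection{Li's Stability Conditions}
Replacing $(\alpha,H)$ by a common multiple only rescales $k$ and $a$. We may therefore assume that $H=H_1+H_2$, where $H_1$ and $H_2$ are very ample and span $N$. We write $\cO(1)$ for the line bundle $H$, and $\partial$ for the derivative in $x$ in the direction $H$.

\begin{fprop}\label{P:Li}
There are $a_0\geq1$, $C$, and a continuous family $\sigma_{x,a}$, for $x\in N$ and $a\geq a_0$, with central charge $P_{x+iaH}$ and the following properties.
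\begin{enumerate}
\item Stable objects satisfy $\|G\|_{x,a}\leq C|P_{x+iaH}(G)|$.
\item Let $L$ be one of $H_1$, $H_2$, or a line bundle with class in $N$ fixed in advance. The phases of $G\otimes L$ for $\sigma_{x,a}$ are those of $G$ for $\sigma_{x+c_1(L),a}$.
\item Skyscraper sheaves have phases in $[-\pi/4,\pi/4]$, and all sheaves have phases in $[-\pi/4,n\pi+\pi/4]$. Objects with phases in a bounded interval have cohomology in a bounded range of degrees, independent of $x$ and $a$.
\item For each sheaf $F$ and all large $a$, we have $\theta^+_{\lambda H,a}(F)<\pi/2$ whenever $\lambda\geq Ca$.
\item If $\theta^+_{0,a}(G)<\pi/2$, then $H^j(M,G(l))=0$ for $j>0$ and $l\geq Ca$.
\end{enumerate}
\end{fprop}

\begin{proof}
The line bundles $H_1,H_2$ give an embedding $\iota\colon M\to\mathbf P$ into a product of two projective spaces. Put $d=\dim\mathbf P$. We use the version of Li's construction in \cite[Proposition 4.3]{Cheng}. It gives stability conditions on $\mathbf P$, continuous in $a>0$, with central charge $\int e^{iaH}\ch$ in our convention, such that:
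\begin{itemize}
\item skyscraper sheaves are semistable of phase $0$;
\item the support constant is independent of $a\geq1$, in the norm that weights the part of $\ch$ of dimension $j$ by $a^j$;
\item twisting by a fixed line bundle moves all phases by $o(1)$ as $a\to\infty$.
\end{itemize}
For rational $a$, semistability is defined by pulling back to a power of an elliptic curve.

On an abelian variety, skyscraper sheaves are stable for every numerical stability condition \cite[Theorem 1.1]{FLZ}, and hence so are line bundles, by Fourier--Mukai transform. So $\cO_{\mathbf P}(l)$ is semistable, of phase $d\arg(l+ia)+2\pi j$. The integer $j$ is independent of $a$ by continuity, and of $l$ by the third property. The nonzero maps $\cO_{\mathbf P}(l)\to\cO_p\to\cO_{\mathbf P}(l)[d]$ confine the phase to $[0,d\pi]$. Taking $l=\pm1$ and $a\to0$ shows that $j=0$.

The sheaf $\iota_*\cO_M$ has a finite resolution by sums of line bundles, beginning with $\cO_{\mathbf P}$. Thus, for large $a$, tensoring with it does not increase $\theta^+$. By Polishchuk's theorem \cite[Corollary 2.2.2]{Pol}, this implies that there is a stability condition on $M$ in which $G$ has the phases of $\iota_*G$. Its twists by $H_1$ and $H_2$ give stability conditions at the integral points $x$. Inserting $\td(\mathbf P)$ and moving $x$ by a bounded amount change the central charge by $O(1/a)$ in norm. The resulting small deformations glue by (D1). This gives the family, with (1), and with (2) for $H_1$ and $H_2$.

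Part (3) follows by testing against the objects $\cO_p[j]$ and using Serre duality. A fixed line bundle $L$ and its inverse have resolutions by sums of powers of $\cO(1)$, which we truncate far to the left. By (3), twisting by $L$ then moves phases by $o(1)$, so (2) follows from (D1). For (4), resolve $\iota_*F$ by line bundles, whose phases are $d\arg(\lambda+ia)+o(1)$. For (5), the group $H^j(M,G(l))$ is dual to $\Hom(\iota_*G,\omega_{\mathbf P}(-l)[d-j])$, and the target has phase at least $j\pi-\pi/4$ when $l\geq Ca$.
\end{proof}

A section $s$ of $\cO(d)$ \emph{kills} $G$ if the map $s\colon G(-d)\to G$ is zero.

\begin{flemma}\label{L:kill}
If twisting by $\cO(-d)$ moves phases by less than $\pi$, then the objects killed by $s$ form a closed class.
\end{flemma}

\begin{proof}
Let $A\to G\to B$ be a triangle with $\theta^+(A)\leq\theta^-(B)$, where $s$ kills $G$. The map $s$ on $B$ factors through a map $A(-d)[1]\to B$, and the map $s$ on $A$ factors through a map $A(-d)\to B[-1]$. Both of these vanish by comparison of phases.
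\end{proof}

\subsection{Real Families and Their $t$-Structures}
Fix a compact box in $\R^{\ell+1}$ containing $0$. For $q=(q_0,\dots,q_\ell)$ in this box, put
\begin{align*}
W=W_{x,a,q}\coloneqq\prod_{j=1}^\ell(1-q_ja\partial)\,(\cos a\partial-q_0\sin a\partial)P_x.
\end{align*}
The positive constants $c$ and $C$ may now depend on the box.

\begin{fprop}\label{P:real}
The central charges $W+ia\partial W$ at $x+tH$, for $t\in\Hb$, lift to a family that is continuous in all parameters and has the following properties.
\begin{enumerate}
\item Put $x'=x+(\Re t)H$ and $a'=a+\Im t$. The support constant for $\|\cdot\|_{x',a'}$ is at most $C$, and the phases differ from those of $\sigma_{x',a'}$ by at most $C$. For $\Im t\geq Ca$, the lift is a small deformation of $\sigma_{x',a'}$.
\item For real $t$, stable objects satisfy $(\partial W)^2-W\partial^2W\geq c\,(\partial W)^2$.
\item Let $\cT_{x,a,q}$ be the class $\{\theta^+<\pi/2\}$ at $t=0$. If $q=(\cot\vartheta,0,\dots,0)$ with $\vartheta\in(0,\pi)$, then $\cT_{x,a,q}=\{\theta^+_{x,a}<\vartheta\}$.
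\end{enumerate}
\end{fprop}

\begin{proof}
Consider pairs $(W,W')=(p(a\partial)P,\,p'(a\partial)P)$, where $p,p'$ are real series with bounded coefficients, $p(0)=1$, and $p'(0)=0$. Call the pair good if $W+iW'$ has a lift satisfying (1). The pair $(\cos a\partial\,P,\sin a\partial\,P)$ is good by Proposition~\ref{P:Li}. For a good pair we have $|W'|\leq C(a/\Im t)|Z|$ on stable objects. So Lemmas~\ref{L:disc}(3) and \ref{L:julia} give, for real $t$,
\begin{align}\label{eq:wr}
W'\partial W-W\partial W'\geq(c/a)W'^2.
\end{align}

We claim that two operations preserve good pairs. The first is $(W,W')\mapsto(W-q_jW',W')$. For real $t$, the linear homotopy between the two central charges lifts by the action of $\widetilde{\mathrm{GL}}{}_2^+(\R)$.

The second is $(W,W')\mapsto(W,a\partial W)$. By \eqref{eq:wr}, a stable object with $|W|\leq\delta\|G\|_{x',a}$ satisfies $W'\cdot a\partial W\geq\delta\|G\|_{x',a}^2$, for some uniform $\delta>0$. So for real $t$ the linear homotopy lifts with uniform support constant, by Lemma~\ref{L:quad} and (D2).

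In both cases Lemma~\ref{L:disc}(2) extends the homotopy over $\Hb$ and preserves the bounds in (1). For $\Im t\geq Ca$, the whole homotopy consists of small deformations of $\sigma_{x',a'}$. This proves the claim.

Now apply the first and then the second operation, for $j=0,\dots,\ell$ in turn. This gives (1), and (2) is \eqref{eq:wr} for the last pair. Part (3) holds because the second operation does not change $\Re Z$ for real $t$.
\end{proof}

\begin{flemma}\label{L:T}
The classes $\cT_{x,a,q}$ have the following properties.
\begin{enumerate}
\item $\cT_{x,a,q}\subseteq\cT_{x'+\lambda H,a',q'}$ if $\lambda\geq C\bigl(|x-x'|+|a-a'|+\max(a,a')|q-q'|\bigr)$.
\item Every sheaf has $\theta^-\geq-\pi/2$ for the stability conditions of Proposition~\ref{P:real} at $t=0$. There is $n_0$ such that every $\cT_{x,a,q}$ contains $\mathrm D^{\leq-n_0}$.
\item Let $G\in\cT_{x,a,q}$ with $|x|+a\leq C_1k$ and $k\geq a_0$. Then $G$ lies in the extension closure of $\mathrm D^{\leq-n_0}$ and the objects $\cO(-l)[j]$ with $j\geq0$ and $k\leq l\leq C_2k$. Moreover, any nonzero map from $G$ to a sheaf has nonzero composite with some map $\cO(-l)\to G$, where $k\leq l\leq C_2k$. Here $C_2$ depends on $C_1$ but not on $G$ or $k$.
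\end{enumerate}
\end{flemma}

\begin{proof}
A stable object of phase $\pi/2$ has $\partial W\geq c\|G\|_{x,a}/a$. The derivatives of $W$ in $x$ and $a$ are at most $C\|G\|_{x,a}/a$, and those in $q$ are at most $C\|G\|_{x,a}$. So $\dot W>0$ on these objects along the segment joining the two points in (1), and (1) follows from (D3).

By (1), $\cT_{x,a,q}[1]\subseteq\{\theta^+_{x',a}<-\pi/2\}$ for some $x'$, and these objects have no nonzero maps to sheaves. This proves the first part of (2). The second part holds because the phases of sheaves are bounded.

For (3), part (1) and Proposition~\ref{P:Li}(5) show that $G(l)$ has no higher cohomology for $l\geq Ck$. In particular $G\in\mathrm D^{\leq0}$. Fix an exact sequence
\begin{align*}
0\to E\to E_{n+n_0}\to\dots\to E_0\to\cO_{\mathrm{diag}}\to0
\end{align*}
on $M\times M$, with $E_j$ a sum of copies of $\cO(-m_j)\boxtimes\cO(-m_j)$. Apply the corresponding integral transforms to $G(l)$, with $l=\lceil Ck\rceil+\max m_j$. The kernel $E_j$ gives a sum of nonnegative shifts of $\cO(-m_j)$, and $E$ gives an object of $\mathrm D^{\leq n}$. This proves the first assertion. The second holds because the map to $G(l)$ coming from $E_0$ has its cone in $\mathrm D^{\leq-1}$.
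\end{proof}

\section{Large Volume Limits of General Inverse $\sigma_k$ Equations}\label{sec:3}

We first record the behaviour of the threshold.

\begin{flemma}\label{L:tau}
The number $\tau=\tau_g(\alpha)$ is finite. For $t>\tau$ and $d=\dim V$, we have $w_V(t)\geq(t-\tau)^d(V\cdot H^d)/d!$. If $\delta>0$ and the $n$-jet of $g'$ is close enough to that of $g$, then $\tau_{g'}(\alpha)\leq\tau+\delta$.
\end{flemma}

\begin{proof}
Suppose that $\tau$ is finite. The derivatives of $w_V$ are the corresponding functions for the effective cycles $V\cdot H^j$. Hence $w_V$ is a polynomial in $t-\tau$ with nonnegative coefficients. This gives the lower bound and also $0\leq w_V^{(j)}(t)\leq(n/(t-\tau))^jw_V(t)$. Replacing $g$ by $g'$ applies the operator $(g'/g)(d/dt)$ to $w_V$, so the last assertion follows. The same estimate, starting from $g=1$, shows that $\tau<\infty$ for every $g$. Any curve shows that $\tau>-\infty$.
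\end{proof}

\subsection{Hyperbolic Directions}
Until Section~\ref{sec:3.3} we assume that $g$ is a \emph{model function}, that is,
\begin{align*}
g(y)=\frac{\sin(\vartheta-\varepsilon y)}{\sin\vartheta}\prod_{j=1}^\ell(1-b_jy),\qquad\vartheta\in(0,\pi),\quad\varepsilon>0,\quad b_j\in\R.
\end{align*}
Every function in $\mathcal{LP}$ is a limit of model functions. For $R\geq a_0$, put $a=\sqrt{\varepsilon^2s^2+R^2}$ and
\begin{align*}
g_{s,R}(y)\coloneqq\Bigl(\cos ay-\varepsilon s\cot\vartheta\,\frac{\sin ay}{a}\Bigr)\prod_{j=1}^\ell(1-b_jsy).
\end{align*}
The coefficient of $y^j$ is a homogeneous polynomial of degree $j$ in $(s,R)$, even in $R$, and $g_{s,0}(y)=g(sy)$. For real or complex $(x,s)$, define
\begin{align*}
W\coloneqq g_{s,R}(\partial)P_x,\qquad Y\coloneqq W+iR\,\partial W.
\end{align*}

For real $(x,s)$, we have $W=W_{x,a,q}$ with $q=(s/a)(\varepsilon\cot\vartheta,b_1,\dots,b_\ell)$, which stays in a fixed box. We call the phases given by Proposition~\ref{P:real} at $t=0$ the \emph{normalized phases}. Rescaling the imaginary part gives a stability condition $\Sigma^R(x,s)$ with central charge $Y$, the same stable objects, and the same class $\cT^R(x,s)=\{\theta^+<\pi/2\}$. We abbreviate $\cT^{a_0}$ to $\cT$. A stable object with phase in $(0,\pi)$ has $\partial W>0$, and we call $\mu=W/\partial W$ its \emph{slope}.

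By (D2), the normalized phases are Lipschitz in $(x,s)$ with local constant $C/a$. Together with Lemma~\ref{L:T}(1), this gives a constant $\epsilon_1>0$ such that
\begin{align}
&\cT^R(x,s)\subseteq\cT^{R'}(x+C\max(R,R')H,s),\label{eq:RR}\\
&\cT^R(x,s)[1]\subseteq\cT^R(x',s)\quad\text{if }|x-x'|\leq\epsilon_1a.\label{eq:shift}
\end{align}

\begin{fdefi}[Hyperbolic direction]
A class $u\in\alpha+\R H$ is \emph{hyperbolic} if, for every $R\geq a_0$, the central charges $Y$ at the points $(x+zu,z)$ lift to a continuous family $\Sigma_{x,z}$ over $N\times\Hb$ such that:
\begin{itemize}
\item $\Sigma_{x,s}=\Sigma^R(x+su,s)$ for real $s$;
\item the support constants grow at most polynomially in $(x,z)$;
\item the phases of sheaves are bounded.
\end{itemize}
\end{fdefi}

Such a family is unique by (D1). For the same reason, twisting by $\cO(1)$ acts on it by $x\mapsto x+H$. A dot will denote $d/dz$ along the line $(x+zu,z)$. For a tuple $\bs$ of sections of powers of $\cO(1)$, let $\cC(\bs)$ be the class of objects killed by all of them.

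\begin{flemma}\label{L:hyp}
Let $u$ be hyperbolic. The following hold with constants independent of $u$ and $R$.
\begin{enumerate}
\item Sheaves have phases in $[-C,C]$ for all $\Sigma_{x,z}$.
\item $\|\partial Y\|_{\Sigma_{x,z}}\leq C/R$. After decreasing $\epsilon_1$, the class $\cC(\bs)$ is closed if the degrees of the sections are at most $\epsilon_1R$.
\item Stable objects satisfy $\Im(W\overline{\partial W})\geq0$. Along real $z$, phases do not increase and slopes do not decrease. In particular, $\cT^R(x,s)\subseteq\cT^R(x+ku,s+k)$ for $k\geq0$.
\end{enumerate}
\end{flemma}

\begin{proof}
Part (1) holds for real $z$, and so everywhere, because $\theta^+$ and $-\theta^-$ are bounded and subharmonic. For real $z$, stable objects have $|\partial W|\leq|Y|/R$ and $\|G\|_{x+zu,a}\leq C(a/R)|Y|$. This gives the bound in (2) on $\R$, and Lemma~\ref{L:disc}(1) gives it on $\Hb$. The closedness follows from (D2) and Lemma~\ref{L:kill}. Part (3) follows from Lemma~\ref{L:disc}(3), the remark after Lemma~\ref{L:julia}, and (D3).
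\end{proof}

By (D3), the statement about slopes applies to the smallest and largest slopes of any object whose phases stay in $(0,\pi)$. Likewise, by Proposition~\ref{P:real}(2), these slopes increase at rate at least $c$ when $x$ moves in the direction $H$.

\begin{flemma}\label{L:start}
There is $T$ such that $\alpha+tH$ is hyperbolic for all $t\geq T$. The families depend continuously on $t$, and $\Sigma_{x,ik}$ is a small deformation of $\sigma_{x,kt}$ for $k\geq R$.
\end{flemma}

\begin{proof}
Fix real $(x,s)$. Proposition~\ref{P:real} gives a tempered disc in the direction $H$ with central charge $W+ia\partial W$. Lemma~\ref{L:disc}(2) continues it to discs with central charge $W+i\rho\,\partial W$, for $\rho\in[R,a]$. Let $y$ be the imaginary part of the disc parameter. For $y\geq Ca$, all these stability conditions are small deformations of Li's. So Lemma~\ref{L:julia} gives $\Im(W\overline{\partial W})\geq cy|\partial W|^2$, and therefore $\|\partial W\|\leq1/(\rho+cy)$. Integrating (D2) in $\rho$, we find that the stable objects at $(x+iyH,s)$ for $\rho=R$ satisfy
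\begin{align}\label{eq:start}
\|G\|_{x,a+y}\leq C\,\frac{a+y}{R+y}\,|Y(G)|.
\end{align}
The phases of sheaves are bounded on each of these discs. By subharmonicity they are bounded uniformly.

Now let $u=\alpha+tH$ and $z=s+ib$. The point $(x+zu,z)$ is obtained from $(x+su+ibtH,s)$ by adding $ib(\alpha,1)$. With $y=bt$, this changes $Y(G)$ by at most $Cb(a+y)^{-1}\|G\|_{x+su,a+y}$. By \eqref{eq:start}, the change has norm at most $C/t$. For large $t$, the small deformations form the required family.
\end{proof}

\subsection{The A Priori Estimate}

\begin{fprop}\label{P:apriori}
Fix $\delta_0>0$ and $T$. There is $c>0$ with the following property. Let $\tau_g(\alpha)+\delta_0\leq t\leq T$, and suppose that $\alpha+t'H$ is hyperbolic for all $t'\geq t$. Then, for $u=\alpha+tH$ and all $R\geq a_0$, every $\Sigma_{x,z}$-stable object satisfies
\begin{align}\label{eq:apriori}
\Im(W\overline{\partial W})\geq c\,\Im z\,|\partial W|^2.
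\end{align}
\end{fprop}

\begin{proof}
We prove two statements by descending induction on $e=n,\dots,0$. The positive constants $\eta_e$ and $\gamma_e$ in them are independent of $t$, $R$, $F$, and $\bs$.
\begin{enumerate}
\item[$(A_e)$] Every sheaf $F$ with support of dimension at most $n-e$ lies in $\cT(s(u-\eta_eH),s)$ for all large $s$.
\item[$(B_e)$] If $\bs$ is a regular sequence of $e$ sections of degrees at most $\epsilon_1R$, then \eqref{eq:apriori} holds with $c=\gamma_e$ for the stable objects of $\cC(\bs)$.
\end{enumerate}
The proposition is $(B_0)$.

By Proposition~\ref{P:Li}(4), every sheaf $F$ lies in $\cT^R(CRH,0)$ for all large $R$. By \eqref{eq:RR} and Lemma~\ref{L:hyp}(3), there is then $\lambda_F$ with
\begin{align}\label{eq:sheaf}
F\in\cT(su+\lambda_FH,s)\quad\text{for all }s\geq0.
\end{align}
Sheaves of finite length are invariant under twisting, so $(A_n)$ holds. Objects with finite support have $\partial W=0$, so $(B_n)$ holds.

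\smallskip\noindent
\textbf{Step 1: $(A_{e+1})$ and $(B_{e+1})$ imply $(A_e)$.}
Every sheaf has a filtration whose quotients are twists of structure sheaves of integral subvarieties. A fixed twist is negligible as $s\to\infty$. So it suffices to treat $F=\cO_V$, with $V$ integral of dimension $d=n-e$. Fix a small $\delta<\delta_0$, and let $k$ be large depending on $V$.

At the point $(k(u-\delta H),k)$ we have $W(\cO_V)=k^dw_V(t-\delta)+O(k^{d-1})>0$. We also have $\theta^+(\cO_V)<3\pi/2$ there, by \eqref{eq:sheaf} and \eqref{eq:shift}. Hence $\cO_V$ has a factor of phase less than $\pi/2$, and there is a nonzero map
\begin{align*}
A\to\cO_V,\qquad A\in\cT(k(u-\delta H),k).
\end{align*}
By Lemma~\ref{L:T}(3), some composite $\cO(-l)\to A\to\cO_V$ with $k\leq l\leq Ck$ is a nonzero section $h$ of $\cO_V(l)$. Let $F'$ be the cokernel of $h\colon\cO_V(-l)\to\cO_V$.

Fix a regular sequence of $e$ sections vanishing on $V$. For large $k$, a general lift of $h$ to $M$ extends it to a regular sequence $\bs$ of length $e+1$, and $F'\in\cC(\bs)$. Put $R=l/\epsilon_1$. Both $\cO_V$ and $\cO_V(-l)$ lie in $\cT^R(CRH,0)$, and hence so does $F'$.

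Differentiating $(B_{e+1})$ at the real axis gives $\dot W\geq\gamma_{e+1}\partial W$ for the stable objects of $\cC(\bs)$ of phase $\pi/2$. By (D3) and \eqref{eq:RR}, it follows that
\begin{align*}
F'\in\cT\bigl(s(u-\tfrac12\gamma_{e+1}H)+CkH,\,s\bigr)\quad\text{for all }s\geq0.
\end{align*}
Take $s=Kk$, where $K$ is a large constant independent of $V$, and consider $\cT'=\cT(su-\delta kH,s)$. It contains $F'$ by the last display. It contains $A$ by Lemma~\ref{L:hyp}(3). It contains $\mathcal I_V(-l)[1]$ by \eqref{eq:sheaf} and \eqref{eq:shift}.

Let $\varphi\colon\cO_V\to B$ be a map to an object that is semistable of phase at least $\pi/2$ at this point. Then $\varphi$ vanishes on $A$, so $\varphi\circ h$ vanishes on $\cO_M(-l)$. Since $\Hom(\mathcal I_V(-l)[1],B)=0$, it vanishes on $\cO_V(-l)$. Thus $\varphi$ factors through $F'$, and so $\varphi=0$. We conclude that $\cO_V\in\cT'$. This proves $(A_e)$ with $\eta_e=\min(\eta_{e+1},\delta/2K)$.

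\smallskip
In the remaining steps we deduce $(B_e)$ from $(A_e)$.

\smallskip\noindent
\textbf{Step 2: a gain over a long interval.}
There is a uniform constant $K$ such that, for $k$ large depending on $t$, $R$, and $\bs$,
\begin{align}\label{eq:gain}
\cC(\bs)\cap\cT^R(x,k)\subseteq\cT^R\bigl(Kk(u-\tfrac12\eta_eH),Kk\bigr)\quad\text{whenever }|x-ku|\leq k.
\end{align}
Indeed, let $V$ be the zero scheme of $\bs$. The Koszul complex shows that any $G\in\cC(\bs)$ is a direct summand of the derived tensor product $G\otimes\cO_V$. If also $G\in\cT^R(x,k)$, then by Lemma~\ref{L:T}(3) this product lies in the extension closure of $\mathrm D^{\leq-n_0}$ and the objects $\cO_V(-l)[j]$, with $j\geq0$ and $l\leq Ck$. For large $K$, all these objects lie in the right side of \eqref{eq:gain}, by $(A_e)$ and \eqref{eq:RR}.

\smallskip\noindent
\textbf{Step 3: an infinitesimal gain.}
We claim that there is a uniform $\delta>0$ with the following property. For fixed $t$, $R$, $\bs$, $x$, and all large $s$, every $\Sigma_{x,s}$-stable $G\in\cC(\bs)$ satisfies
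\begin{align}\label{eq:flat}
|W|\leq\delta s|\partial W|\quad\Longrightarrow\quad\dot W/\partial W\geq\delta.
\end{align}
Suppose not. Then there is a sequence of data $(t,R,\bs,x,G,k)$, whose index we omit, with these properties. The number $k$ is so large that $R+|x|=o(k)$ and Step~2 applies. The object $G\in\cC(\bs)$ is $\Sigma_{x,k}$-stable with phase in $(0,\pi)$ and slope $o(k)$. Finally, $\limsup\dot W(G)/\partial W(G)\leq0$.

Write $\|\cdot\|=\|\cdot\|_{x+ku,k}$. After passing to a subsequence, the values of $W(G)/\|G\|$ at the points
\begin{align*}
\bigl(x+k(1+w)u+kvH,\ k(1+w)\bigr)
\end{align*}
converge to a real polynomial $F(w,v)$, with $F(0,0)=0$ and $\partial_wF(0,0)\leq0$.

\emph{We first show that $F(w,0)\equiv0$.} Choose a uniform $\kappa>0$ so that the normalized phases of $G$ lie in $(\pi/4,3\pi/4)$ for real $|w|,|v|\leq\kappa$. Fix $\beta\in(0,1]$. The class $u+\beta H$ is hyperbolic, so the line $v=\beta w$ carries a disc. We consider the phases of $G$ on this disc.

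For fixed $w\in(0,\kappa]$, move first along $H$ and then along $u$. This shows that all slopes of $G$ are at least $c\beta wk-o(k)$. Since $R=o(k)$, all phases of $G$ tend to $0$. In the same way, they tend to $\pi$ for $w\in[-\kappa,0)$. They are bounded by a uniform constant on all of $\Hb$, by Lemma~\ref{L:hyp}(1), because $G$ has cohomology in a bounded range of degrees. Comparing $\theta^+$ and $\theta^-$ with the Poisson integrals of their boundary values, we obtain
\begin{align*}
\arg w-C|w|\leq\liminf\theta^-(G)\leq\limsup\theta^+(G)\leq\arg w+C|w|\qquad(\Im w>0).
\end{align*}
We have $Y(G)=W(G)+o(\|G\|)$. Hence $\Re\bigl(F(w,\beta w)/w\bigr)\geq0$ on a half-disc of radius $\kappa'$ independent of $\beta$. Since $F$ is real, this holds on the whole disc. The value at $w=0$ is real and at most $C\beta$. So Harnack's inequality gives $|F(w,\beta w)/w|\leq3C\beta$ for $|w|\leq\kappa'/2$. Letting $\beta\to0$ proves that $F(w,0)\equiv0$.

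\emph{We now contradict Step 2.} Choose $k=z_0<z_1<\dots<z_J=Kk$, with $J$ bounded and with steps so short that the normalized phases move by less than $\pi/8$ in each. The norms attached to these points are uniformly equivalent. Starting from $G_0=G$, we construct triangles $A_j\to G_{j-1}\to G_j$ such that, at $z=z_j$:
\begin{itemize}
\item $A_j$ lies in $\cT^R$;
\item $G_j$ has phases in $(0,\pi)$ and slopes $o(k)$;
\item the class of $G_j$ differs from that of $G$ by $o(\|G\|)$.
\end{itemize}
At $z_j$, the stable factors of $G_{j-1}$ have normalized phases in $(\pi/4,3\pi/4)$. So the norm of each is comparable to its value of $k\partial W$, and their total norm is comparable to $\|G\|$. Their slopes are at least $-o(k)$, by Lemma~\ref{L:hyp}(3). The sum of their values of $W$ is $o(\|G\|)$, because $F(w,0)\equiv0$. Therefore the sum of their values of $|W|$ is $o(\|G\|)$. If $\epsilon\to0$ slowly enough, the factors with slope greater than $\epsilon k$ have total norm $o(\|G\|)$. We let $A_j$ be the part of the filtration formed by these factors.

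Fix a small $\eta\leq\eta_e/2$, and put $\cT'=\cT^R(Kk(u-\eta H),Kk)$. Since $G\in\cT^R(x+ku+o(k)H,k)$, Step~2 gives $G\in\cT'$. Each $A_j[1]$ lies in $\cT'$, by Lemma~\ref{L:hyp}(3) and \eqref{eq:shift}. Hence $G_J\in\cT'$. But $G_J$ is nonzero and has slopes $o(k)$ at $(Kku,Kk)$. After the shift by $-\eta KkH$ its slopes are negative, so its phases exceed $\pi/2$. This contradiction proves \eqref{eq:flat}.

\smallskip\noindent
\textbf{Step 4: proof of $(B_e)$.}
Fix $t$, $R$, $\bs$, and $x$. Let $k$ be large and $s\in[k,2k]$. We apply Lemma~\ref{L:quad} to the class $\cC(\bs)$ along the path $z=s+ib$, $0\leq b\leq\beta k$. We use the norm $\|\cdot\|_{x+su,k}$ and the functionals $W$, $U_0=k\partial W$, $U_1=k\dot W$ at $z=s$. The hypothesis at $b=0$ follows from \eqref{eq:flat} and the support property.

For $R\leq\beta k$ and $r=b/(R+b)$, Taylor's formula gives
\begin{align*}
\Re Y=W+O(\beta^2)\|\cdot\|,\qquad\frac k{R+b}\,\Im Y=U_r+O(\beta^2)\|\cdot\|.
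\end{align*}
So the lemma applies for a small uniform $\beta$, with $\kappa_b=Ck/(R+b)$. At $b=\beta k$ it gives $\|G\|\leq C|Y(G)|$, and hence $|R\,\partial W|\leq(CR/k)|Y|$, for the stable objects of $\cC(\bs)$. Now $(B_e)$ follows from Lemma~\ref{L:julia}, with $I=[1,2]+i\beta$ and $W'=R\,\partial W$.
\end{proof}

\begin{fthm}\label{T:hyp}
Let $g$ be a model function. Then $\alpha+tH$ is hyperbolic for every $t>\tau_g(\alpha)$, and the families depend continuously on $t$. Moreover, locally uniformly in $t$,
\begin{align}\label{eq:markov}
\|\partial^jY\|_{\Sigma_{x,z}}\leq C(R+\Im z)^{-j}\qquad(j\geq1).
\end{align}
\end{fthm}

\begin{proof}
Assume the hypotheses of Proposition~\ref{P:apriori}, and write $z=s+ib$. Then \eqref{eq:apriori} gives $\|\partial W\|\leq1/(R+cb)$ for all $x$. Let $G$ be $\Sigma_{x,z}$-stable. By Lemma~\ref{L:hyp}(2) and (D2), its mass at $x+vH$ is at most $C|Y(G)|$ for real $|v|\leq R$. So $|\partial W(G)|\leq C|Y(G)|/(R+b)$ on this interval. This is a polynomial in $v$ of degree at most $n$, and therefore $R|\partial^2W(G)|\leq C|Y(G)|/(R+b)$ at $v=0$. This proves \eqref{eq:markov} for $j=1$. Repeating the argument for the polynomial $Y(G)$ on the interval $|v|\leq R+b$ proves it for all $j$.

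The point $(x+z(u-\delta H),z)$ is obtained from $(x-\delta sH+zu,z)$ by adding $-i\delta bH$. By \eqref{eq:markov}, this changes the central charge by $O(\delta)$ in norm. The small deformations show that $u-\delta H$ is hyperbolic for $0\leq\delta\leq\delta_1$, where $\delta_1>0$ does not depend on $t$ or $R$. Starting from Lemma~\ref{L:start}, we reach $t=\tau_g(\alpha)+\delta_0$ in finitely many steps. Since $\delta_0$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Proof of the Main Theorem}\label{sec:3.3}
Now let $g\in\mathcal{LP}$ be arbitrary. In our convention, $Z_{k,t}=g(ik\partial)P_{ik(\alpha+tH)}$.

\begin{proof}[Proof of Theorem~\ref{T:main}]
$(1)\Rightarrow(2)$. Let $\chi$ have eigenvalues in $\Gamma^n_f$. For some $\delta>0$, the same is true of $\chi+t\omega$ for all $t\geq-\delta$ \cite[Lemma 2.5]{Lin1}. In a frame that diagonalizes this form, the coefficients of $(e^{\chi+t\omega}\wedge g(\omega))^{(d,d)}$ are partial derivatives of $f$ of order $n-d$. They are positive on $\Gamma^n_f$ \cite[Lemma 2.4]{Lin1}. Hence $w_V(t)>0$ for all $V$.

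\smallskip
$(2)\Rightarrow(1)$. We use the following numerical criterion \cite[Theorem 1.1]{FLZZ}; see also \cite{CNX,FM}. Suppose that a general inverse $\sigma_k$ polynomial $\hat f$ has strictly right-Noetherian diagonal restriction, and that the corresponding integrals satisfy $\hat w_M(0)=0$ and $\hat w_V(0)\geq\epsilon\,V\cdot H^{\dim V}$ for some $\epsilon>0$ and all proper subvarieties $V$. Then $\alpha$ contains a smooth form with eigenvalues in $\partial\Gamma^n_{\hat f}$.

Take $c_*=n!\,w_M(0)/H^n>0$ and $\hat f=f-c_*$. Its diagonal restriction is strictly right-Noetherian, and $\hat w_V=w_V$ for $V\neq M$. So the hypotheses hold by Lemma~\ref{L:tau}. Finally, $\partial\Gamma^n_{\hat f}\subset\Gamma^n_f$ by \cite[Theorem 2.4]{Lin1}.

\smallskip
For the remaining implications, let $g^\flat$ be a model function whose $n$-jet is within $\epsilon$ of that of $g$. The symbols $W$, $Y$, $\Sigma$, and $\cT$ refer to $g^\flat$ and $R=a_0$. The number $k$ is large depending on $g^\flat$. At $x=0$ and $z=ik$, for $u=\alpha+tH$ with $t\geq-1/2$, we have
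\begin{align}\label{eq:close}
|Y(G)-Z_{k,t}(G)|\leq C\epsilon\,\|G\|_{0,k(1+t)},
\end{align}
with $C$ independent of $g^\flat$.

\smallskip
$(2)\Rightarrow(3)$. In this part $c$, $C$, and $T_0$ are independent of $g^\flat$. Choose $\delta\in(0,1/2)$ with $\tau_g(\alpha)<-3\delta$. For small $\epsilon$, Lemma~\ref{L:tau} and Theorem~\ref{T:hyp} show that $\alpha+tH$ is hyperbolic for all $t\geq-\delta$.

There is $T_0$ such that, for $t\geq T_0$, the central charge of $\Sigma_{x,ik}$ is close in norm to that of $\sigma_{x,kt}$. Then $\Sigma_{x,ik}$ is the corresponding small deformation. Indeed, this holds for very large $t$ by Lemma~\ref{L:start}, and so for all $t\geq T_0$ by (D1).

The stability conditions $\Sigma_{\lambda H,ik}$ for the directions $\alpha+tH$ form a disc in the variable $\zeta=\lambda+ik(t+\delta)\in\Hb$. On this disc $\Im(W\overline{\partial W})\geq0$, by Lemma~\ref{L:hyp}(3). For $t\geq T_0$ we have $\|\partial W\|\leq C/\Im\zeta$. So Lemma~\ref{L:julia} gives $\|\partial W\|\leq C/(\delta k)$ for all $t\geq0$.

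By \eqref{eq:markov}, $\|R\,\partial^2W\|=O(k^{-2})$ for $t\in[0,T_0]$, with a constant that depends on $g^\flat$. Hence $\|\partial Y\|\leq C/(\delta k)$ on this interval for large $k$. Applying (D2) as $t$ decreases from $T_0$, we find that the $\Sigma_{0,ik}$-stable objects satisfy
\begin{align*}
\|G\|_{0,k(1+t)}\leq C_1|Y(G)|\qquad(t\geq0),
\end{align*}
with $C_1$ independent of $g^\flat$. Now fix $g^\flat$ with $\epsilon$ small compared with $1/C_1$. By \eqref{eq:close}, the small deformations of $\Sigma_{0,ik}$ with central charges $Z_{k,t}$ satisfy Definition~\ref{D:lvl}.

\smallskip
$(3)\Rightarrow(2)$. By Definition~\ref{D:lvl}(ii) and \eqref{eq:close}, there is $\delta>0$ with the following property for all small $\epsilon$. For fixed $x$, large $k$, and $t\geq-\delta$, the central charge $Y$ at $(x+ik(\alpha+tH),ik)$ lifts to a small deformation of $\sigma^g_{k,\max(t,0)}$.

Suppose that $t_0=\tau_{g^\flat}(\alpha)\geq-\delta$. For $t>t_0$, this lift equals $\Sigma_{x,ik}$, since the two agree for large $t$. So $\|\partial W\|_{\Sigma_{x,ik}}\leq C/k$ for $t\in(t_0,t_0+1]$ and large $k$. Lemma~\ref{L:julia}, with $I=i[1,2]$, gives $\dot W\geq c\,\partial W$ on the stable objects of phase $\pi/2$ at all real points. Here $c>0$ is independent of $t$ and $x$.

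Each $\cO_V$ lies in $\cT(\lambda H,0)$ for some $\lambda$. By (D3),
\begin{align*}
\cO_V\in\cT\bigl(\lambda H+s(\alpha+t'H),s\bigr)\quad\text{for all }s\geq0\text{ and }t'\geq t-c/2.
\end{align*}
By Lemma~\ref{L:T}(2), the phases of $\cO_V$ at these points lie in $[-\pi/2,\pi/2)$, so $W(\cO_V)\geq0$. Letting $s\to\infty$ gives $\int_Ve^{\alpha+t'H}g^\flat(H)\geq0$. Thus $t_0\leq t-c/2$, which is absurd for $t$ close to $t_0$. Hence $\tau_{g^\flat}(\alpha)<-\delta$. Letting $g^\flat\to g$, we obtain $\tau_g(\alpha)\leq-\delta$.

\smallskip
It remains to treat a skyscraper sheaf $\cO_p$. The twist of $\sigma^g_{k,t}$ by $\cO(-1)$ is a small deformation of $\sigma^g_{k,t}$ for large $t$, and hence for all $t$ by (D1). By Lemma~\ref{L:kill}, applied to the hyperplane sections through $p$, the stable factors of $\cO_p$ are supported at $p$. So their central charges are integers and their phases lie in $\pi\mathbb Z$. These phases vanish for large $t$ by Proposition~\ref{P:Li}(3), and for all $t$ by continuity. Since $Z_{k,t}(\cO_p)=1$, there is only one factor.
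\end{proof}

\section{Some Applications}\label{sec:4}

We first locate the solutions of the untwisted equation. They lie exactly on the boundary of the region where the large volume limit exists.

\begin{fprop}
Let $g\in\mathcal{LP}$, and suppose that $\alpha$ contains a solution of $f(\lambda)=0$ with eigenvalues in $\partial\Gamma^n_f$. For rational $t$, the pair $(g,\alpha+tH)$ defines a large volume limit if and only if $t>0$.
\end{fprop}

\begin{proof}
The solution is a limit of forms with eigenvalues in $\Gamma^n_f$, obtained by adding positive multiples of $\omega$. So the proof of $(1)\Rightarrow(2)$ gives $\tau_g(\alpha)\leq0$. Since $w_M(0)=0$, Lemma~\ref{L:tau} gives $\tau_g(\alpha)=0$. Now apply Theorem~\ref{T:main}, using $\tau_g(\alpha+tH)=\tau_g(\alpha)-t$.
\end{proof}

\begin{fexmp}
Let $n=2$ and $g=\sin(\vartheta-y)/\sin\vartheta$, and put $\beta=\alpha-H\cot\vartheta$. With $v=\ch(G)\td(M)$, the central charge in Bridgeland's convention is
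\begin{align*}
Z_{k,0}=-v_2+ik\beta v_1+\tfrac{k^2}2\bigl(\beta^2-H^2\csc^2\vartheta\bigr)v_0.
\end{align*}
Theorem~\ref{T:main} gives the conditions that $\beta$ is ample and $\beta^2>H^2\csc^2\vartheta$. These agree with the conditions in the usual construction by tilting and the Bogomolov inequality \cite{AB}. In higher dimensions, the subvarieties of all intermediate dimensions enter.
\end{fexmp}

We finish with the tensor product theorem.

\begin{proof}[Proof of Theorem~\ref{T:tensor}]
The function $g=\sin(\vartheta-y)/\sin\vartheta$ is a model function, with $\ell=0$ and $\varepsilon=1$, and $\Gamma^n_f=\{\sum\arccot\lambda_j<\vartheta\}$. The proof of $(1)\Rightarrow(2)$ gives $\tau_g(\alpha)<0$. By Theorem~\ref{T:hyp}, the class $\alpha-\delta H$ is hyperbolic for some $\delta>0$.

Put $\mathcal S(x,a)=\{\theta^+_{x,a}<\vartheta\}$, which equals $\cT_{x,a,\cot\vartheta}$ by Proposition~\ref{P:real}(3). For $s>0$ large, Lemma~\ref{L:T}(1) gives
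\begin{align*}
\mathcal S(x,s)\subseteq\cT(x+(C/s)H,s),\qquad\cT(x,s)\subseteq\mathcal S(x+(C/s)H,s).
\end{align*}
Combining these inclusions with Lemma~\ref{L:hyp}(3), we get
\begin{align*}
\mathcal S(0,a)\subseteq\mathcal S\bigl(k\alpha+(2C/a-\delta k)H,\,a+k\bigr)\subseteq\mathcal S(k\alpha,a+k)
\end{align*}
as soon as $\delta k\geq2C/a$. This holds for all $k\geq1$ when $a$ is large. By Proposition~\ref{P:Li}(2), the resulting inclusion is \eqref{eq:tensor}.

Conversely, assume \eqref{eq:tensor}, and let $V$ be a subvariety. By Proposition~\ref{P:Li}(4) and Lemma~\ref{L:T}(1), we have $\cO_V(l)\in\mathcal S(0,a)$ for some large $a$ and $l$. Hence $\cO_V\in\mathcal S(lH+k(\alpha+tH),a+k)$ for all $k\geq1$ and $t\geq0$. By Lemma~\ref{L:T}(2), the functional $W_{x,a+k,\cot\vartheta}$ is nonnegative on $\cO_V$ at these points $x$. Letting $k\to\infty$ gives $w_V(t)\geq0$.
\end{proof}

\end{document}
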